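\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
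\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}

\title[Hamiltonian structure of the NLS for repulsive interactions]{The Hamiltonian structure of the nonlinear Schr\"odinger equation from arbitrary repulsive interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons in $\R^d$, $d\ge1$, interacting through a pair potential $v_N:\R^d\to[0,\infty]$ which concentrates at the origin and has scattering energy asymptotic to $\kappa/N$. Hard spheres in the Gross--Pitaevskii regime are included. We prove that the Poisson bracket, the Hamiltonian functional and the Hamiltonian vector field of the $N$-body problem converge, at bounded energy per particle, to those of the Gross--Pitaevskii hierarchy with coupling $\kappa$. In the defocusing case, this extends the derivation of the Hamiltonian structure of the cubic nonlinear Schr\"odinger equation (NLS) by Mendelson, Nahmod, Pavlovi\'c, Rosenzweig and Staffilani, which concerns smooth potentials and smooth states. The flows converge as well: for all data of bounded energy per particle if $d\le 4$, and for well-prepared data in every dimension while the NLS solution is smooth.
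\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many of the equations used to describe large quantum systems are Hamiltonian, and so are the microscopic models which they replace. One expects a scaling limit to carry over the solutions together with the two objects that generate them, a Poisson bracket and an energy. We study this expectation for the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_t\phi=-\Delta\phi+2\kappa|\phi|^2\phi,\qquad \phi:\R\times\R^d\to\C,\quad \kappa\ge0,
\end{equation}
whose Hamiltonian and Poisson bracket are
\begin{equation}\label{nlsham}
\cH_{NLS}(\phi)=\int|\nabla\phi|^2+\kappa|\phi|^4,\qquad
\{F,G\}=-i\int\Big(\frac{\delta F}{\delta\phi}\frac{\delta G}{\delta\bar\phi}-\frac{\delta F}{\delta\bar\phi}\frac{\delta G}{\delta\phi}\Big).
\end{equation}
The microscopic model is a gas of $N$ bosons with Hamiltonian
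\begin{equation}\label{HN}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{1\le i<j\le N}v_N(x_i-x_j).
\end{equation}

The structure \eqref{nlsham} was first derived from \eqref{HN} by Mendelson, Nahmod, Pavlovi\'c, Rosenzweig and Staffilani \cite{MNPRS}, who built on the classical work of Marsden, Morrison and Weinstein \cite{MMW}; see \cite{Vlasov} for the Vlasov analogue. They realize the BBGKY and Gross--Pitaevskii (GP) hierarchies as Hamiltonian systems on Lie--Poisson manifolds of density matrices with Schwartz kernels. They show that the bracket and the Hamiltonian of the first converge to those of the second, and that the GP structure pulls back to \eqref{nlsham} under $\phi\mapsto(|\phi^{\otimes k}\rangle\langle\phi^{\otimes k}|)_{k}$. Their repulsive potentials are
\begin{equation}\label{soft}
v_N(x)=\frac{2}{N-1}N^{d\beta}V(N^\beta x),\qquad 0\le V\in C_c^\infty(\R^d),\quad \int V=1,\quad 0<\beta<1.
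\end{equation}

The convergence of Hamiltonians in \cite{MNPRS} takes place on bounded sets of smooth hierarchies. It therefore detects only $\int v_N$, and does not see the correlations which the particles develop at short distances. In the GP regime ($d=3$, $\beta=1$) these correlations change the coupling constant. For hard spheres, $\int v_N$ is infinite. This leads to our first question.

\begin{ques}\label{q1}
Can the Hamiltonian structure of the NLS be derived, with the correct coupling constant, for all repulsive short-range interactions and on all states of bounded energy per particle?
\end{ques}

The derivation of the \emph{dynamics} in the three-dimensional GP regime is due to Erd\H{o}s, Schlein and Yau \cite{ESY09,ESY10}, for bounded decaying potentials. Other proofs, with rates, were given by Pickl \cite{Pickl}, Benedikter, de Oliveira and Schlein \cite{BOS}, Brennecke and Schlein \cite{BS}, and Brennecke and Kroschinsky \cite{BK}. Jeblick, Leopold and Pickl \cite{JLP} treated $d=2$, and Chong, Lee and Sun \cite{CLS} studied a hard-core limit of soft potentials. In these works the potential is integrable. For ground states, hard cores have been covered since the work of Lieb, Seiringer and Yngvason \cite{LSY,LS}; see also \cite{NRS}. We know of no derivation of the time-dependent equation for hard spheres, nor of one in the GP regime for $d\ge4$. Since \cite{MNPRS} does not address the dynamics, we also ask the following.

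\begin{ques}\label{q2}
Do the Hamiltonian structures converge strongly enough to imply the convergence of the flows?
\end{ques}

Theorem \ref{thm:main} answers Question \ref{q1} affirmatively in every dimension. The potential is assumed to be even, nonnegative and concentrated at the origin, and its scattering energy must be asymptotic to $\kappa/N$. This last condition is also necessary (Proposition \ref{prop:sharp}). No regularity, radial symmetry, local integrability or scaling form is required. Theorem \ref{thm:flow} answers Question \ref{q2}. In particular, it derives the time-dependent GP equation for hard spheres.

Our method is to leave the states arbitrary and put the correlations into the observables. We then regard one particle as moving in a medium perforated by the others. Several ingredients come from earlier work. The correlation factor goes back to Jastrow \cite{Jastrow}, and one-body inequalities of the type in Lemma \ref{lem:scat}\ref{sc5} to Dyson \cite{Dyson}. Correlations are built into the quantity to be differentiated in \cite{Pickl,BK}, and annihilation operators act on Jastrow factors in \cite{BBCOS}. Testing against a corrector is the method of Cioranescu and Murat \cite{CM} in homogenization, where crowded holes are handled through their capacity in \cite{GHV}. The energy cutoff of Section \ref{sec:flows} comes from \cite{ESY09,ESY10}, and the use of de Finetti measures for uniqueness from \cite{CHPS,ALR}. The main new estimate is Proposition \ref{prop:inter}. It computes the commutator of $H_N$ with a dressed annihilation operator using only the quadratic form of $H_N$.

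\begin{remark}
We do not treat attractive potentials, which the algebraic results of \cite{MNPRS} allow, and we obtain no rate in $N$. Our observables have finite rank, since those of \cite{MNPRS} with distributional kernels need not have expectations in states of finite energy. For $d\ge5$ and general data, we show that every limit point solves the GP hierarchy, but not that it is unique.
\end{remark}

\section{Statements of main results and outline of proofs}\label{sec:results}

\subsection{The interactions and the $N$-body structure}
We use the convention $0\cdot\infty=0$. For measurable $W:\R^d\to[0,\infty]$ and $\la\ge1$, set
\begin{equation}\label{JW}
J_W(u)=\int|\nabla u|^2+\la u^2+W(1-u)^2,\qquad e_\la(W)=\inf_{u\in H^1(\R^d;\R)}J_W(u).
\end{equation}
We call $e_1(v/2)$ the \emph{scattering energy} of $v$. The potentials $v_N:\R^d\to[0,\infty]$ are always even and measurable, and our hypotheses are
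\begin{enumerate}[(A1)]
\item $Ne_1(v_N/2)\to\kappa\in[0,\infty)$;
\item $N\int_{|x|>r}v_N\to0$ for every $r>0$.
\end{enumerate}

\begin{ex}\label{ex}
(a) Let $d\ge3$, $\ell=N^{-1/(d-2)}$ and $v_N=\ell^{-2}V(\cdot/\ell)$, where $V:\R^d\to[0,\infty]$ is even and integrable outside some ball. By scaling, (A1) and (A2) hold with $\kappa=\inf_{u\in H^1}\int|\nabla u|^2+\frac12V(1-u)^2$. For $d=3$ this is $4\pi a$, where $a$ is the scattering length of $V$. Hard spheres with exclusion distance $a/N$ are a special case.

(b) For $d=2$, hard discs with exclusion distance $e^{-2\pi N/\kappa}$ satisfy (A1) and (A2).

(c) The even potentials \eqref{soft} satisfy (A1) and (A2) for every $\beta>0$. If $(d-2)\beta<1$, then $\kappa=1$, because $\int W-\ip{W}{(1-\Delta)^{-1}W}\le e_1(W)\le\int W$. If $(d-2)\beta=1$, then $\kappa\in(0,1)$, as in (a). If $(d-2)\beta>1$, then $\kappa=0$, since the support has capacity $o(1/N)$. Thus for $d\ge4$ the coupling seen by finite-energy states differs from that in \cite{MNPRS} even for some $\beta<1$.
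\end{ex}

For $n\le N$, consider the form
\[
\cE_n(\Phi,\Psi)=\sum_{j=1}^n\int\nabla_j\ol\Phi\cdot\nabla_j\Psi+\sum_{i<j\le n}\int v_N(x_i-x_j)\ol\Phi\Psi .
\]
It is closed on the space $\cQ_n$ of symmetric $\Psi\in H^1(\R^{dn})$ with $\cE_n(\Psi):=\cE_n(\Psi,\Psi)<\infty$. We define $H_N$ as the self-adjoint operator associated with $\cE_N$ on the closure of $\cQ_N$ in the bosonic space $L^2_s(\R^{dN})$.

A \emph{state} is a nonnegative operator $\rho=\sum_at_a|\Psi_a\rangle\langle\Psi_a|$ of trace one on $L^2_s(\R^{dN})$. Quadratic functionals of $\Psi$ are extended to states by averaging with the weights $t_a$. As in \cite{MNPRS}, the Hamiltonian is $\cH_N(\rho)=N^{-1}\sum_at_a\cE_N(\Psi_a)\in[0,\infty]$, and the bracket of $\Tr(A\rho)$ with $\Tr(B\rho)$ is $\Tr(-iN[A,B]\rho)$. If $A$ and $A^*$ are bounded both on $L^2_s$ and on $\cQ_N$, we accordingly set
\begin{equation}\label{AH}
\{A,\cH_N\}(\Psi)=-i\big(\cE_N(A^*\Psi,\Psi)-\cE_N(\Psi,A\Psi)\big),\qquad\Psi\in\cQ_N.
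\end{equation}

\subsection{The infinite-particle structure}
Given states $\rho_N$ with reduced density matrices $\gamma_N^{(k)}$, we write $\rho_N\to\Gamma=(\gamma^{(k)})_{k\ge1}$ if $\gamma_N^{(k)}\to\gamma^{(k)}$ weak-$*$ in the trace class for every $k$. This topology on hierarchies is compact and metrizable. The weak quantum de Finetti theorem \cite{AN,LNR} states that each such limit has the form
\[
\Gamma_\mu=\Big(\int|\phi^{\otimes k}\rangle\langle\phi^{\otimes k}|\,d\mu(\phi)\Big)_{k\ge1}
\]
for a unique phase-invariant Borel probability measure $\mu$ on the closed unit ball of $L^2(\R^d)$. We give the ball its weak topology. By Stone--Weierstrass, convergence of $\Gamma_\mu$ is equivalent to weak convergence of $\mu$. We set
\[
\cH_{GP}(\Gamma_\mu)=\int\cH_{NLS}\,d\mu\in[0,\infty].
\]
For Schwartz kernels this is $\Tr(-\Delta\gamma^{(1)})+\kappa\Tr(\delta(x_1-x_2)\gamma^{(2)})$, the GP Hamiltonian of \cite{MNPRS}.

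Let $\cP$ be the complex span of the monomials
\begin{equation}\label{mono}
F(\phi)=\prod_{i=1}^k\ip{\phi}{h_i}\ip{g_i}{\phi},\qquad k\ge1,\quad g_i,h_i\in\Sc(\R^d).
\end{equation}
We identify \eqref{mono} with the trace functional $F(\Gamma)=\ip{g_1\otimes\dots\otimes g_k}{\gamma^{(k)}h_1\otimes\dots\otimes h_k}$, so that $F(\Gamma_\mu)=\int F\,d\mu$. These functionals separate hierarchies. The space $\cP$ is closed under the bracket \eqref{nlsham}, which on $\cP$ is the Lie--Poisson bracket of the GP hierarchy by \cite[Theorem 2.12]{MNPRS}. When $\cH_{GP}(\Gamma_\mu)<\infty$, we put
\begin{equation}\label{FH}
\{F,\cH_{GP}\}(\Gamma_\mu)=\int dF[\phi](\cX(\phi))\,d\mu(\phi),\qquad \cX(\phi)=-i(-\Delta\phi+2\kappa|\phi|^2\phi).
\end{equation}
The equations $\frac{d}{dt}F(\Gamma)=\{F,\cH_{GP}\}(\Gamma)$, $F\in\cP$, are the weak form of the GP hierarchy.

\subsection{Derivation of the Hamiltonian structure}
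The usual $N$-body observables need not preserve $\cQ_N$, so we modify them slightly. Let $\omega$ be the minimizer of \eqref{JW} for $W=v_N/2$, and let $f=1-\omega$. The length $\la^{-1/2}$ is the range of the correlations described by $f$.

\begin{mydef}[Dressed observables]
For $X=(x_1,\dots,x_n)$, let $w(x;X)=\prod_{j=1}^nf(x-x_j)$. For $g\in\Sc(\R^d)$, define $b(g):L^2_s(\R^{d(n+1)})\to L^2_s(\R^{dn})$ by
\[
(b(g)\Psi)(X)=\int\ol{g(x)}\,w(x;X)\Psi(x,X)\,dx.
\]
For a monomial \eqref{mono}, let $F_{N,\la}=b(h_1)^*\cdots b(h_k)^*b(g_k)\cdots b(g_1)$ on $L^2_s(\R^{dN})$, and extend linearly to $\cP$. Replacing $w$ by $1$ defines $b_0(g)$ and $F_N^0$.
\end{mydef}

The operators $b(g)$ commute with each other, so $F_{N,\la}$ depends only on $F$. The undressed operator $F_N^0$ is the embedding used in \cite{MNPRS}: the number $\Tr(F_N^0\rho)$ is the value of $F$ on the reduced density matrices of $\rho$.

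\begin{thm}[Hamiltonian structure]\label{thm:main}
Let $d\ge1$, assume {\rm(A1)} and {\rm(A2)}, and let $F,G\in\cP$.
\begin{enumerate}[(i)]
\item\label{m1} \emph{Poisson bracket.} There is $C$ such that, for every $\la\ge1$ and all sufficiently large $N$, the operator norms satisfy
\[
\|F_{N,\la}-F_N^0\|\le C\la^{-1/2},\qquad \big\|-iN[F_{N,\la},G_{N,\la}]-\{F,G\}_{N,\la}\big\|\le C(\la^{-1}+N^{-1}).
\]
\item\label{m2} \emph{Hamiltonian.} If $\rho_N\to\Gamma_\mu$, then $\liminf\cH_N(\rho_N)\ge\cH_{GP}(\Gamma_\mu)$. For every $\mu$ there are states $\rho_N\to\Gamma_\mu$ with $\cH_N(\rho_N)\to\cH_{GP}(\Gamma_\mu)$.
\item\label{m3} \emph{Hamiltonian vector field.} If $\rho_N\to\Gamma_\mu$ and $\sup_N\cH_N(\rho_N)<\infty$, then
\[
\lim_{\la\to\infty}\limsup_{N\to\infty}\big|\{F_{N,\la},\cH_N\}(\rho_N)-\{F,\cH_{GP}\}(\Gamma_\mu)\big|=0.
\]
\end{enumerate}
\end{thm}

Part \ref{m2} is variational convergence in the sense of De Giorgi. For $d=3$ it is close to the results of \cite{LSY,LS,NRS}. Part \ref{m3} assumes nothing about the correlations of $\rho_N$, and the energy need not converge to $\cH_{GP}(\Gamma_\mu)$.

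\begin{prop}\label{prop:sharp}
Assume {\rm(A2)} and let $\kappa\in[0,\infty)$. The conclusion of Theorem \ref{thm:main}\ref{m2} holds with coupling $\kappa$ if and only if {\rm(A1)} holds.
\end{prop}

\subsection{The connection with the NLS flow}
For $d\le4$, let $S_t$ denote the global flow of \eqref{nls} on $H^1(\R^d)$.

\begin{thm}[Hamiltonian flows]\label{thm:flow}
Assume {\rm(A1)} and {\rm(A2)}. Let $\rho_N\to\Gamma_{\mu_0}$ with $\sup_N\cH_N(\rho_N)<\infty$, and set $\rho_N(t)=e^{-itH_N}\rho_Ne^{itH_N}$.
\begin{enumerate}[(i)]
\item\label{f1} For every $d\ge1$, each subsequence has a further subsequence along which $\rho_N(t)\to\Gamma(t)$ locally uniformly in $t$. The limit satisfies $\cH_{GP}(\Gamma(t))\le\limsup\cH_N(\rho_N)$ and
\begin{equation}\label{GPeq}
F(\Gamma(t))=F(\Gamma(0))+\int_0^t\{F,\cH_{GP}\}(\Gamma(s))\,ds,\qquad F\in\cP.
\end{equation}
\item\label{f2} If $d\le4$, then for every $k$, weak-$*$ and locally uniformly in $t$,
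\[
\gamma_N^{(k)}(t)\to\int|(S_t\phi)^{\otimes k}\rangle\langle(S_t\phi)^{\otimes k}|\,d\mu_0(\phi).
\]
The convergence is in trace norm if $\mu_0$ is carried by the unit sphere.
\item\label{f3} Let $d\ge1$, and let $\phi\in C([0,T];H^s)$, $s>\frac d2+5$, solve \eqref{nls} with $\|\phi(0)\|_2=1$. Suppose that $\gamma_N^{(1)}(0)\to|\phi(0)\rangle\langle\phi(0)|$ and $\cH_N(\rho_N)\to\cH_{NLS}(\phi(0))$. Then $\gamma_N^{(k)}(t)\to|\phi(t)^{\otimes k}\rangle\langle\phi(t)^{\otimes k}|$ in trace norm, uniformly on $[0,T]$, for every $k$.
\end{enumerate}
\end{thm}

For hard spheres with exclusion distance $a/N$ in $\R^3$, part \ref{f2} yields $i\partial_t\phi=-\Delta\phi+8\pi a|\phi|^2\phi$. The case $d=4$ of \ref{f2} uses a uniqueness theorem from the preprint \cite{CHS}; nothing else in the paper depends on it.

\subsection{Organization of the paper}
Section \ref{sec:not} fixes notation, and Section \ref{sec:pre} studies the variational problem \eqref{JW}. In Section \ref{sec:N} we show that, for typical $X$, the product $w(\cdot;X)$ nearly solves this problem for the potential created by all of $x_1,\dots,x_n$. We deduce Theorem \ref{thm:main}\ref{m1} and the commutator estimate. Section \ref{sec:inf} passes to the limit and completes the proofs of Theorem \ref{thm:main} and Proposition \ref{prop:sharp}. Theorem \ref{thm:flow} is proved in Section \ref{sec:flows}.

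\section{Notation}\label{sec:not}

Inner products are antilinear in the first entry. Constants in $\lesssim$ and $O(\cdot)$ may depend on $d$, $\kappa$, and fixed test functions or truncation levels. They do not depend on $N$, $n$, $\la$, $X$ or the wave functions, unless a subscript says so. We always have $n<N$.

\begin{center}\small
\begin{tabular}{ll}
\textbf{Symbol}&\textbf{Meaning}\\\hline
$\theta$&$1/(d+1)$\\
$G_\la$&the kernel of $(\la-\Delta)^{-1}$\\
$\ip{\zeta}{\psi}_\la$, $\|\psi\|_\la$&$\int\nabla\ol\zeta\cdot\nabla\psi+\la\ol\zeta\psi$ and its norm\\
$q_W(\zeta,\psi)$, $q_W(\psi)$&$\int\nabla\ol\zeta\cdot\nabla\psi+W\ol\zeta\psi$ and $q_W(\psi,\psi)$\\
$\cD_W$&$\{\psi\in H^1(\R^d):q_W(\psi)<\infty\}$\\
$\|\Psi\|_*^2$&$\|\Psi\|^2+N^{-1}\cE_n(\Psi)$, for $\Psi\in\cQ_n$\\
$e$, $m$, $\eta$&the pair quantities of Section \ref{ssec:pair}\\
$Z$, $Y$, $\sigma$, $c(X)$, $q_X$&the quantities of Section \ref{ssec:jas}
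\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:pre}

\subsection{Some elementary facts}
If $0\le U\le1$, then H\"older's inequality with exponent $d+1$ and the Gagliardo--Nirenberg inequality give
\begin{equation}\label{rare}
\int U|\psi|^2\le\|U\|_1^\theta\|\psi\|_{2(d+1)/d}^2\lesssim\|U\|_1^\theta\|\psi\|_2\|\psi\|_{H^1}.
\end{equation}
If $1-r\in H^1\cap L^\infty$, then $r\nabla\psi-\psi\nabla r=\nabla\psi-2(1-r)\nabla\psi+\nabla((1-r)\psi)$. For a fixed Schwartz vector field $\xi$, it follows that
\begin{equation}\label{current}
\Big|\int\xi\cdot(r\nabla\psi-\psi\nabla r)-\int\xi\cdot\nabla\psi\Big|\lesssim\|1-r\|_2\|\psi\|_{H^1}.
\end{equation}

\begin{lemma}\label{lem:loc}
Let $\rho_N\to\Gamma_\mu$ with $\cH_N(\rho_N)$ bounded. Let $K$ be a bounded operator on $L^2(\R^{dk})$ with $\|1_{|x|>L}K\|\to0$ as $L\to\infty$. Then $\Tr(K\gamma_N^{(k)})\to\int\ip{\phi^{\otimes k}}{K\phi^{\otimes k}}\,d\mu$.
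\end{lemma}
\begin{proof}
We may replace $K$ by $1_{|x|\le L}K$. The operator $1(-\Delta\le M)1_{|x|\le L}K$ is compact. By Cauchy--Schwarz and the kinetic energy bound, the remainder contributes $O(M^{-1/2})$, both for $\gamma_N^{(k)}$ and for its limit.
\end{proof}

\subsection{The scattering problem}
\begin{lemma}\label{lem:scat}
Let $e_\la(W)<\infty$. Then $J_W$ has a unique minimizer $u$, and $0\le u\le1$. With $p=1-u$, the following hold.
\begin{enumerate}[(i)]
\item\label{sc1} $q_W(p,\psi)=\la\int u\psi$ for $\psi\in\cD_W$. Also $q_W(u'-u)\le J_W(u')-J_W(u)$ whenever $J_W(u')<\infty$.
\item\label{sc2} $(\la-\Delta)u$ is a positive measure of mass $\la\int u=e_\la(W)$.
\item\label{sc3} If $\psi\in H^1$, or if $\psi$ is bounded and $\nabla\psi\in L^2$, then
\[
q_W(p\psi)=\int p^2|\nabla\psi|^2+\la\int up|\psi|^2.
\]
\item\label{sc4} The identity in \ref{sc1} also holds for $\psi=\psi_1\psi_2$ with $\psi_1\in H^1$ and $\psi_2\in\cD_W$.
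\item\label{sc5} For $\psi\in\cD_W$, we have $q_W(\psi)\ge\int|p\nabla\psi-\psi\nabla p|^2+\la\int u|\psi|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Existence and uniqueness follow from Fatou's lemma and strict convexity, and $0\le u\le1$ follows by truncation. Expanding $J_W$ at $u$ gives \ref{sc1}.

For $0\le\psi\in C_c^\infty$ and $t>0$, the competitor $\min(u+t\psi,1)$ does not increase the potential term. Hence $\|u\|_\la\le\|u+t\psi\|_\la$, and so $(\la-\Delta)u\ge0$. Let $\chi_\ep=\exp(-\ep(1+|x|^2)^{1/2})$, for which $|\nabla\chi_\ep|+|\Delta\chi_\ep|\lesssim\ep\chi_\ep$. Testing \ref{sc1} with $p\chi_\ep$ gives
\[
\la\int u\chi_\ep-\int(u-\tfrac12u^2)\Delta\chi_\ep=\int\chi_\ep\big(|\nabla u|^2+\la u^2+Wp^2\big).
\]
Letting $\ep\to0$, we find $\la\int u=e_\la(W)$, which proves \ref{sc2}. In particular $u$ is the convolution of $G_\la$ with a finite measure, so $\nabla u\in L^1$.

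For bounded $\psi$, test \ref{sc1} with $p|\psi|^2\chi_\ep$. The term containing $\nabla\chi_\ep$ tends to zero because $\nabla p\in L^1$, and we obtain \ref{sc3}. The case $\psi\in H^1$ follows by density. Consequently, multiplication by $\nabla p$ and by $W^{1/2}p$ is bounded from $H^1$ to $L^2$. Both sides of the identity in \ref{sc4} are therefore continuous in $(\psi_1,\psi_2)\in H^1\times\cD_W$, and \ref{sc4} follows from the case of bounded functions.

In \ref{sc5} we may likewise assume that $\psi$ is bounded. Testing \ref{sc1} with $|\psi|^2/(p+\ep)$ gives
\[
\la\int\frac{u|\psi|^2}{p+\ep}\le q_W(\psi)-\int\Big|\nabla\psi-\frac{\psi\nabla p}{p+\ep}\Big|^2.
\]
Now use $p+\ep\le1+\ep$ and let $\ep\to0$.
\end{proof}

\subsection{The pair problem}\label{ssec:pair}
Recall that $\omega$ is the minimizer for $W=v_N/2$. It is even. Write $e=e_\la(v_N/2)$ and $m=(\la-\Delta)\omega$, so that $m$ and $\la\omega$ both have mass $e$.

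\begin{lemma}\label{lem:pair}
For fixed $\la$, we have $Ne\to\kappa$ and $N\omega\to\kappa G_\la$ in $L^1$.
\end{lemma}
\begin{proof}
Clearly $e\le\la e_1(v_N/2)=O_\la(1/N)$. For $r>0$ and large $N$, the potential is integrable on $\{|x|>r\}$, and there $m=\frac12v_Nf$ by Lemma \ref{lem:scat}\ref{sc1}. Thus $Nm(\{|x|>r\})\to0$ by (A2). Since $\omega=G_\la*m$ and translations are continuous in $L^1$, we get $\|N\omega-NeG_\la\|_1\to0$.

This proves the lemma for $\la=1$. Denote the corresponding minimizer by $\tilde\omega$. As $0\le\tilde\omega\le1$ and $\tilde\omega\to0$ in $L^1$,
\[
N\|\tilde\omega\|_2^2\le\|N\tilde\omega-\kappa G_1\|_1+\kappa\int G_1\tilde\omega\to0.
\]
The general case follows from $e_1(v_N/2)\le e\le e_1(v_N/2)+(\la-1)\|\tilde\omega\|_2^2$.
\end{proof}

For each $\la$, fix an even function $0\le\eta=\eta_\la\in C_c(\R^d)$ with $\int\eta=1$ and $\|\eta-\la G_\la\|_1\le\la^{-1/\theta}$. This is an approximate identity as $\la\to\infty$. From now on $N$ is so large, depending on $\la$, that
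\begin{equation}\label{large}
Ne\le\kappa+1,\qquad\|\la N\omega-\kappa\eta\|_1\le(\kappa+1)\la^{-1/\theta}.
\end{equation}

\section{Geometric structure for the dressed $N$-body problem}\label{sec:N}

\subsection{One particle in the field of the others}\label{ssec:jas}
Fix $X=(x_1,\dots,x_n)$. Let $\omega_j$, $f_j$, $W_j$ be the translates of $\omega$, $f$, $v_N/2$ by $x_j$. For $B\subset\{1,\dots,n\}$, put $w_B=\prod_{j\in B}f_j$ and $W_B=\sum_{j\in B}W_j$. Write $W_X=\sum_jW_j$ and $q_X=q_{W_X}$, and define
\[
\hat w_j=\prod_{l\ne j}f_l,\qquad Z=\sum_j\omega_j,\qquad Y=\sum_j\omega_j\hat w_j,\qquad\sigma=\frac\kappa N\sum_j\eta(\cdot-x_j).
\]
The identity $1-w=\sum_j\omega_j\prod_{l>j}f_l$ and \eqref{large} give
\begin{equation}\label{basic}
0\le Y\le1-w\le\min(1,Z),\qquad\|Z\|_1\lesssim\la^{-1},\qquad\|\la Z-\sigma\|_1\lesssim\la^{-1/\theta}.
\end{equation}
For $\Psi\in\cQ_{n+1}$, symmetry gives
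\begin{equation}\label{slice}
\int q_X(\Psi(\cdot,X))\,dX=\frac{\cE_{n+1}(\Psi)}{n+1}.
\end{equation}

\begin{lemma}\label{lem:prod}
For every $B$ and $\psi\in H^1$,
\begin{equation}\label{hardy}
q_{W_B}(w_B\psi)\le\|\nabla\psi\|_2^2+\la\int(1-w_B)|\psi|^2.
\end{equation}
Moreover, $J_{W_B}(1-w_B)\le|B|e$.
\end{lemma}
\begin{proof}
We induct on $B$. Let $j\notin B$ and $r=w_B$. By Lemma \ref{lem:scat}\ref{sc3} and $f_j\le1$,
\begin{equation}\label{step}
q_{W_j+W_B}(f_jr\psi)\le q_{W_B}(r\psi)+\la\int\omega_jf_jr^2|\psi|^2.
\end{equation}
Since $(1-r)+\omega_jf_jr^2\le1-f_jr$, this gives \eqref{hardy}. Inequality \eqref{step} also holds for $\psi=1$. Combine it with
\[
\omega_jf_jr^2+(1-f_jr)^2-(1-r)^2=\omega_jr(2-r)\le\omega_j
\]
and $\la\int\omega_j=e$ to obtain the second assertion.
\end{proof}

In particular $J_{W_X}$ has a minimizer, which we call $u_X$; let $p_X=1-u_X$. We compare $w$ with $p_X$ by means of the \emph{crowding function}
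\[
c(X)=e\sum_j\min\Big(1,\sum_{l\ne j}K(x_j-x_l)\Big),\qquad K=\frac{\omega*(m+\la\omega)}{e}.
\]
If $e=0$, then $v_N=0$ a.e.\ and we take $c=0$. Note that $K\ge0$ and $\|K\|_1=2e/\la$. Apply \eqref{rare} in the variable $x_j$ to the $j$th term of $c$, and sum over $j$. This gives
\begin{equation}\label{crowd}
\int c(X)|\Phi|^2\lesssim\la^{-\theta}\|\Phi\|_*^2,
\end{equation}
both for $\Phi=\Phi(X)\in\cQ_n$ and for $\Phi=\Phi(x,X)\in\cQ_{n+1}$.

\begin{lemma}\label{lem:comp}
For a.e.\ $X$, we have $u_X\le Z$, and each of
\[
q_X(w-p_X),\qquad\la\|Z-u_X\|_1,\qquad\la\|Z-Y\|_1
\]
is at most $c(X)$.
\end{lemma}
\begin{proof}
Let $\psi=(u_X-Z)_+$. Where $\psi>0$, both $\psi$ and $p_X$ are at most $1-Z\le f_j$. Hence $\psi\in\cD_{W_X}$, and Lemma \ref{lem:scat}\ref{sc1} gives
\[
\ip{u_X}{\psi}_\la=\sum_j\int W_jp_X\psi\le\sum_j\int W_jf_j\psi=\ip{Z}{\psi}_\la.
\]
Thus $\psi=0$, that is, $u_X\le Z$.

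Next, testing the equation of $\omega_j$ with $u_X-\omega_j=f_j-p_X\in\cD_{W_j}$ gives
\[
\ip{\omega_j}{u_X}_\la+\int W_jf_jp_X=e.
\]
Also $\ip{\omega_j}{\omega_l}_\la=(\omega*m)(x_j-x_l)\le eK(x_j-x_l)$. For any set of indices $A$, we therefore have
\begin{align*}
0&\le\Big\|u_X-\sum_{j\in A}\omega_j\Big\|_\la^2+\sum_{j\in A}\int W_j(p_X-f_j)^2\\
&\le e_\la(W_X)-e\sum_{j\in A}\Big(1-\sum_{l\ne j}K(x_j-x_l)\Big).
\end{align*}
Let $A$ consist of those $j$ for which the last parenthesis is positive. We obtain $ne-e_\la(W_X)\le c(X)$. By Lemmas \ref{lem:scat} and \ref{lem:prod},
\[
q_X(w-p_X)\le ne-e_\la(W_X)=\la\int(Z-u_X).
\]
This proves the first two bounds. Finally,
\[
\la\int(Z-Y)=\la\sum_j\int\omega_j(1-\hat w_j)\le\sum_j\int\la\omega(y)\min\Big(1,\sum_{l\ne j}\omega(x_j+y-x_l)\Big)dy.
\]
By Jensen's inequality for the probability density $\la\omega/e$, this is at most $c(X)$.
\end{proof}

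The next two lemmas control the terms of the commutator in which derivatives fall on $x$ and on $X$, respectively.

\begin{lemma}\label{lem:one}
Let $g\in\Sc$. For a.e.\ $X$ and all $\psi\in\cD_{W_X}$,
\begin{multline*}
\Big|q_X(gw,\psi)+\la\int Y\bar g\psi-\int(-\Delta\bar g+2\sigma\bar g)\psi\Big|\\
\lesssim\big(c(X)+\la^{-1}\big)^{1/2}\Big(\|\psi\|_2^2+q_X(\psi)+\int\sigma|g\psi|^2\Big)^{1/2}.
\end{multline*}
\end{lemma}
\begin{proof}
By the product rule and Lemma \ref{lem:scat}\ref{sc1} for $W_X$,
\[
q_X(gw,\psi)=\int\nabla\bar g\cdot(w\nabla\psi-\psi\nabla w)+q_X(w-p_X,\bar g\psi)+\la\int u_X\bar g\psi.
\]
The first term equals $-\int\psi\Delta\bar g+O(\la^{-1/2}\|\psi\|_{H^1})$, by \eqref{current} and \eqref{basic}. The second is at most $c(X)^{1/2}q_X(\bar g\psi)^{1/2}$ in modulus.

It remains to replace each of $r=\la u_X$ and $r=\la Y$ by $\sigma$. By Lemma \ref{lem:comp} and \eqref{basic},
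\begin{equation}\label{rsigma}
\|r-\sigma\|_1\lesssim c(X)+\la^{-1},\qquad0\le r\le\sigma+\min(\la,|\la Z-\sigma|).
\end{equation}
By \eqref{rare} and \eqref{basic}, $\int\min(\la,|\la Z-\sigma|)|g\psi|^2\lesssim\|\psi\|_{H^1}^2$. We conclude with the inequality
\[
\Big|\int(r-\sigma)\bar g\psi\Big|^2\le\|r-\sigma\|_1\int(r+\sigma)|g\psi|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:drift}
For $\xi_1,\dots,\xi_n\in\C^d$ and $\zeta\in H^1$,
\[
\Big|\int\zeta\sum_j\hat w_j\nabla\omega_j\cdot\xi_j\Big|\lesssim\la^{-\theta/2}\Big(\frac1N\sum_j|\xi_j|^2\Big)^{1/2}\|\zeta\|_{H^1}.
\]
\end{lemma}
\begin{proof}
After an integration by parts, the integral is $-\int\sum_j\omega_j\xi_j\cdot(\hat w_j\nabla\zeta+\zeta\nabla\hat w_j)$. Put $\Xi=(\sum_j\omega_j|\xi_j|^2)^{1/2}$, so that $\|\Xi\|_2^2=(e/\la)\sum_j|\xi_j|^2$. For any $A\subset\{1,\dots,n\}$ we have $\sum_{j\in A}\omega_jw_{A\setminus j}\le1$, as in \eqref{basic}. By Cauchy--Schwarz,
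\[
\sum_{j\in A}\omega_jw_{A\setminus j}|\xi_j|\le\Xi.
\]
Thus the term with $\nabla\zeta$ is at most $\|\Xi\|_2\|\nabla\zeta\|_2$.

For the other term, let $A$ be a uniformly random subset. An ordered pair $j\ne l$ satisfies $j\in A$, $l\notin A$ with probability $1/4$, so
\[
\sum_j\omega_j\xi_j\cdot\nabla\hat w_j=4\,\mathbb E\Big[\Big(\sum_{j\in A}\omega_jw_{A\setminus j}\xi_j\Big)\cdot\nabla w_{A^c}\Big].
\]
The modulus of this is at most $4\,\Xi\,\mathbb E|\nabla w_{A^c}|$. For every $B$, \eqref{hardy}, \eqref{basic} and \eqref{rare} give
\[
\|\zeta\nabla w_B\|_2\le2\|\nabla\zeta\|_2+\Big(\la\int\min(1,Z)|\zeta|^2\Big)^{1/2}\lesssim\la^{(1-\theta)/2}\|\zeta\|_{H^1}.
\]
Multiplying by $\|\Xi\|_2$ completes the proof.
\end{proof}

\subsection{The Poisson bracket of dressed observables}
By Cauchy--Schwarz and \eqref{basic},
\begin{equation}\label{bpoint}
|b(g)\Psi(X)|\lesssim\|\Psi(\cdot,X)\|_2,\qquad|(b(g)-b_0(g))\Psi(X)|\lesssim\la^{-1/2}\|\Psi(\cdot,X)\|_2.
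\end{equation}
The adjoint $b(g)^*\Phi$ is the symmetrization of $g(x)w(x;X)\Phi(X)$.

Both operators preserve finiteness of the energy. Indeed, $\int|\nabla_{x_j}w|^2dx\le\|\nabla\omega\|_2^2\le e$ for each $j$, and $q_X(gw)\lesssim1$ by \eqref{hardy}. The potentials between the points of $X$ are controlled using $0\le w\le1$, and symmetrization does not increase the energy. Hence
\begin{equation}\label{bform}
\|b(g)\Psi\|_*\lesssim\|\Psi\|_*,\qquad\|b(g)^*\Phi\|_*\lesssim\|\Phi\|_*.
\end{equation}
In particular, \eqref{AH} is defined for $A=F_{N,\la}$.

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{m1}]
The first bound follows from \eqref{bpoint}. For the second, let $\Phi\in L^2_s(\R^{dn})$, and let $X_j$ denote $X$ with $x_j$ removed. The definitions give
\begin{multline*}
\big((n+1)b(g)b(h)^*-n\,b(h)^*b(g)\big)\Phi(X)=\Phi(X)\int\bar ghw^2\,dx\\
+\sum_jh(x_j)w(x_j;X_j)\int\ol{g(x)}\big(f(x-x_j)^2-1\big)w(x;X_j)\Phi(x,X_j)\,dx.
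\end{multline*}
Here $\int\bar ghw^2=\ip gh+O(\la^{-1})$. Since $1-f^2\le2\omega$, Young's inequality bounds the norm of the second operator by $2n\|\omega\|_1\|g\|_\infty\|h\|_\infty\lesssim\la^{-1}$. Let $a(g)=((n+1)/N)^{1/2}b(g)$ on $(n+1)$-particle functions. These operators are uniformly bounded and satisfy
\[
[a(g),a(h)]=0,\qquad[a(g),a(h)^*]=N^{-1}\big(\ip gh+O(\la^{-1})\big)
\]
in operator norm.

For monomials $F$ and $G$, replacing $b$ by $a$ multiplies $F_{N,\la}$ and $G_{N,\la}$ by scalars $1+O(N^{-1})$. After this replacement, put both products in the commutator into normal order. The terms without a contraction cancel, and those with two or more contractions are $O(N^{-2})$. The terms with one contraction, multiplied by $-iN$, reproduce the Leibniz expansion of $\{F,G\}$ in \eqref{nlsham}, with an error $O(\la^{-1}+N^{-1})$.
\end{proof}

\subsection{The commutator with the Hamiltonian}
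Define
\begin{gather*}
(T(g)\Psi)(X)=\int\big(-\Delta\bar g(x)+2\sigma(x;X)\bar g(x)\big)\Psi(x,X)\,dx,\\
I_g(\Psi)^2=\kappa\int|g(x_1)|^2\eta(x_1-x_2)|\Psi|^2.
\end{gather*}
By symmetry, $\iint\sigma|g\Psi|^2\le I_g(\Psi)^2$. Since $\int\sigma\,dx\le\kappa$, it follows that
\begin{equation}\label{Tbound}
\|T(g)\Psi\|\lesssim\|\Psi\|+I_g(\Psi).
\end{equation}

\begin{prop}\label{prop:inter}
Let $N/2\le n<N$, $\Phi\in\cQ_n$ and $\Psi\in\cQ_{n+1}$. Then
\[
\big|\cE_{n+1}(b(g)^*\Phi,\Psi)-\cE_n(\Phi,b(g)\Psi)-\ip{\Phi}{T(g)\Psi}\big|\lesssim\la^{-\theta/2}\|\Phi\|_*\big(\|\Psi\|_*+I_g(\Psi)\big).
\]
\end{prop}
\begin{proof}
As $\Psi$ is symmetric, we may replace $b(g)^*\Phi$ by $gw\Phi$. In the difference of the two forms, the potentials between the points of $X$ cancel, and so do the terms containing $\nabla_j\ol\Phi\cdot\nabla_j\Psi$. We split each remaining potential $v_N(x-x_j)=2W_j$ into two halves. The difference then equals
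\[
\int\ol\Phi\,q_X(gw,\Psi(\cdot,X))\,dX+\sum_j\iint\bar g\hat w_j\Big(\nabla_jf_j\cdot(\ol\Phi\nabla_j\Psi-\Psi\nabla_j\ol\Phi)+W_jf_j\ol\Phi\Psi\Big),
\]
where $\nabla_j=\nabla_{x_j}$. All integrals converge absolutely by Cauchy--Schwarz.

The factor $\bar g\hat w_j$ does not depend on $x_j$. We may therefore apply Lemma \ref{lem:scat}\ref{sc4} in the variable $x_j$ to the product $\ol\Phi\Psi$:
\[
\int\Big(\nabla_jf_j\cdot(\ol\Phi\nabla_j\Psi+\Psi\nabla_j\ol\Phi)+W_jf_j\ol\Phi\Psi\Big)dx_j=\la\int\omega_j\ol\Phi\Psi\,dx_j.
\]
Since $\nabla_jf_j=\nabla_x\omega_j$, the difference of the forms is exactly
\[
\int\ol\Phi\Big(q_X(gw,\Psi(\cdot,X))+\la\int Y\bar g\Psi\,dx\Big)dX-2\iint\bar g\Psi\sum_j\hat w_j\nabla_x\omega_j\cdot\nabla_j\ol\Phi.
\]
For the first integral, use Lemma \ref{lem:one}, then Cauchy--Schwarz in $X$, \eqref{crowd} and \eqref{slice}. It equals $\ip{\Phi}{T(g)\Psi}$ up to the stated error. For the second, use Lemma \ref{lem:drift} with $\xi_j=\nabla_j\ol\Phi(X)$ and $\zeta=\bar g\Psi(\cdot,X)$. It is $O(\la^{-\theta/2}\|\Phi\|_*\|\Psi\|_*)$.
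\end{proof}

\section{Geometric structure in the infinite-particle limit}\label{sec:inf}

Throughout, $\Pi$ denotes a finite-rank orthogonal projection in $L^2(\R^d;\C^d)$ with range in $C_c^\infty$. The function $\|\Pi\nabla\phi\|_2^2$ belongs to $\cP$. Along a suitable increasing sequence of such projections, it increases to $\|\nabla\phi\|_2^2\in[0,\infty]$ for every $\phi\in L^2$.

\subsection{The limit of the Hamiltonian}
\begin{proof}[Proof of Theorem \ref{thm:main}\ref{m2}]
\emph{Lower bound.} Passing to a subsequence, we may assume that $\cH_N(\rho_N)$ has a finite limit. Fix $\Pi$, a level $L>0$, and $\chi\in C_c(\R^d)$ with $0\le\chi\le1$. Take $n=N-1$ and $\psi\in\cD_{W_X}$. By Lemma \ref{lem:scat}\ref{sc5}, \eqref{current} and $\|u_X\|_2^2\le\|Z\|_1$,
\[
q_X(\psi)\ge\|\Pi\nabla\psi\|_2^2+\la\int u_X|\psi|^2-C\la^{-1/2}\|\psi\|_{H^1}^2.
\]
We have $\la u_X\ge\min(\sigma,L)-\min(L,|\la u_X-\sigma|)$. By \eqref{rsigma} and \eqref{rare}, therefore,
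\[
\la\int u_X|\psi|^2\ge\int\chi\min(\sigma,L)|\psi|^2-C\big(c(X)+\la^{-1}\big)^\theta\|\psi\|_2\|\psi\|_{H^1}.
\]
Set $\psi=\Psi(\cdot,X)$ and integrate in $X$. H\"older's inequality (note that $2\theta\le1$), \eqref{crowd} and \eqref{slice} give
\[
\frac{\cE_N(\Psi)}N\ge\|\Pi\nabla_x\Psi\|^2+\iint\chi(x)\min(\sigma,L)|\Psi|^2-C\la^{-\theta^2}\|\Psi\|_*^2.
\]

Now average this over $\rho_N$, and let $N\to\infty$ with $\la$ fixed. For $k\ge0$, the expectation of $\chi\sigma^k$ equals that of $\chi(x_1)\prod_{l=2}^{k+1}\kappa\eta(x_1-x_l)$ up to $O_{\la,k}(N^{-1})$. By Lemma \ref{lem:loc} it converges to $\iint\chi(\kappa\eta*|\phi|^2)^k|\phi|^2\,dx\,d\mu$. Approximating $\min(\cdot,L)$ by polynomials on $[0,\kappa\|\eta\|_\infty]$, we obtain
\[
\lim_N\cH_N(\rho_N)\ge\int\Big(\|\Pi\nabla\phi\|_2^2+\int\chi\min(\kappa\eta*|\phi|^2,L)|\phi|^2\Big)d\mu-C'\la^{-\theta^2},
\]
with $C'$ independent of $\la$. Let $\la\to\infty$, using $\eta*|\phi|^2\to|\phi|^2$ in $L^1$ and dominated convergence. Then remove $\Pi$, $\chi$ and $L$ by monotone convergence.

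\emph{Upper bound.} Let $\phi\in C_c^\infty$ with $\|\phi\|_2=1$, and put $\Psi_n=\phi^{\otimes n}\prod_{i<j\le n}f(x_i-x_j)$. Then $\Psi_{n+1}=\phi w\Psi_n=b(\phi)^*\Psi_n$, so $\Psi_n\in\cQ_n$. By \eqref{basic},
\[
(1-C\la^{-1})\|\Psi_n\|^2\le\|\Psi_{n+1}\|^2\le\|\Psi_n\|^2,\qquad\|\Psi_N-\phi\otimes\Psi_{N-1}\|^2\lesssim\la^{-1}\|\Psi_{N-1}\|^2.
\]
By \eqref{slice}, \eqref{hardy}, the bound $|\Psi_{N-1}|\le|\phi\otimes\Psi_{N-2}|$ and Young's inequality,
\begin{align*}
\frac{\cE_N(\Psi_N)}N&\le\Big(\|\nabla\phi\|_2^2+\la N\int(\omega*|\phi|^2)|\phi|^2\Big)\|\Psi_{N-2}\|^2\\
&\le\big(\|\nabla\phi\|_2^2+Ne\|\phi\|_4^4\big)\|\Psi_{N-2}\|^2.
\end{align*}
Let $\la=\la_N\to\infty$ slowly enough that \eqref{large} holds and $Ne\to\kappa$. The normalized $\Psi_N$ then condense in $\phi$, and the $\limsup$ of their energies is at most $\cH_{NLS}(\phi)$.

Consider the set of pairs $(\Gamma,E)$ for which there are $\rho_N\to\Gamma$ with $\limsup\cH_N(\rho_N)\le E$. It is convex, and it is closed by a diagonal argument. We have shown that it contains $((|\phi^{\otimes k}\rangle\langle\phi^{\otimes k}|)_k,\cH_{NLS}(\phi))$ for normalized $\phi\in C_c^\infty$. This extends to all $\phi$ of finite energy with $\|\phi\|_2\le1$: approximate $\phi$ by test functions, and put the missing mass in a wide, flat bump with disjoint support. If $\cH_{GP}(\Gamma_\mu)<\infty$, then by the law of large numbers $(\Gamma_\mu,\cH_{GP}(\Gamma_\mu))$ is a limit of convex combinations of such pairs. If $\cH_{GP}(\Gamma_\mu)=\infty$, we use the same approximation without the energy, together with the lower bound.
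\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Only necessity remains. Suppose that $Ne_1(v_N/2)\to\kappa'\in[0,\infty]$ along a subsequence. The preceding proof applies along subsequences, so $\kappa'=\kappa$ if $\kappa'$ is finite.

Suppose that $\kappa'=\infty$. By weak compactness and Fatou's lemma, $e_1(\min(W,R)1_{|x|\le R})\to e_1(W)$ as $R\to\infty$. Also $t\mapsto e_1(tW)$ is continuous on $[0,1]$ for integrable $W$. Hence, for large $N$ in the subsequence, there are even $0\le\tilde v_N\le v_N$ with $Ne_1(\tilde v_N/2)=\kappa+1$. The lower bound for $\tilde v_N$ then contradicts the upper bound with coupling $\kappa$.
\end{proof}

\subsection{The limit of the Hamiltonian vector field}
Let $\cX_\la F(\Gamma_\mu)$ denote the right side of \eqref{FH} with $|\phi|^2\phi$ replaced by $(\eta*|\phi|^2)\phi$. For $\phi$ in the unit ball, $\|(\eta*|\phi|^2)\phi\|_1\le\|\phi\|_4^2$. If moreover $\phi\in L^4$, then $\eta*|\phi|^2\to|\phi|^2$ in $L^2$. By dominated convergence, whenever $\cH_{GP}(\Gamma)<\infty$,
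\begin{equation}\label{Xla}
|\cX_\la F(\Gamma)|\lesssim1+\cH_{GP}(\Gamma),\qquad\lim_{\la\to\infty}\cX_\la F(\Gamma)=\{F,\cH_{GP}\}(\Gamma).
\end{equation}
Theorem \ref{thm:main}\ref{m3} thus follows from the next proposition.

\begin{prop}\label{prop:vf}
For $F\in\cP$ and $\Psi\in\cQ_N$, we have $|\{F_{N,\la},\cH_N\}(\Psi)|\lesssim_\la\|\Psi\|_*^2$. If $\rho_N\to\Gamma_\mu$ and $\cH_N(\rho_N)\le E$, then
\[
\limsup_{N\to\infty}\big|\{F_{N,\la},\cH_N\}(\rho_N)-\cX_\la F(\Gamma_\mu)\big|\lesssim(1+E)\la^{-\theta/2}.
\]
\end{prop}
\begin{proof}
Let $F$ be the monomial \eqref{mono}, and write $B(g)=b(g_k)\cdots b(g_1)$. Then
\begin{gather*}
\{F_{N,\la},\cH_N\}(\Psi)=-i\big(M(g,h)-\ol{M(h,g)}\big),\\
M(g,h)=\cE_N(B(g)^*B(h)\Psi,\Psi)-\cE_{N-k}(B(h)\Psi,B(g)\Psi).
\end{gather*}
Put $\Phi_i=b(g_{i+1})^*\cdots b(g_k)^*B(h)\Psi$ and $\Psi_i=b(g_{i-1})\cdots b(g_1)\Psi$. We have the telescoping sum
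\[
M(g,h)=\sum_{i=1}^k\Big(\cE_{N-i+1}(b(g_i)^*\Phi_i,\Psi_i)-\cE_{N-i}(\Phi_i,b(g_i)\Psi_i)\Big).
\]
By \eqref{bpoint} and symmetry, each $b(g_l)$ is bounded for the seminorm $I_{g_i}$, and $b(g_l)-b_0(g_l)$ has norm $O(\la^{-1/2})$ for it. Apply Proposition \ref{prop:inter} and \eqref{bform} to each term. Then replace every $b$ by $b_0$ in $\ip{\Phi_i}{T(g_i)\Psi_i}$, using \eqref{Tbound}. The result is
\begin{multline}\label{Mgh}
M(g,h)=\sum_i\ip{b_0(h_k)\cdots b_0(h_1)\Psi}{b_0(g_k)\cdots T(g_i)\cdots b_0(g_1)\Psi}\\
+O\Big(\la^{-\theta/2}\Big(\|\Psi\|_*^2+\sum_iI_{g_i}(\Psi)^2\Big)\Big).
\end{multline}
Since $I_g(\Psi)\lesssim_\la\|\Psi\|$, the first assertion follows.

Now average over $\rho_N$. By Lemma \ref{lem:loc} and Theorem \ref{thm:main}\ref{m2}, the average of $I_g^2$ converges to
\[
\kappa\iint|g|^2|\phi|^2(\eta*|\phi|^2)\,dx\,d\mu\le\|g\|_\infty^2\,\kappa\int\|\phi\|_4^4\,d\mu\le\|g\|_\infty^2E.
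\]
This controls the error in \eqref{Mgh}. Let $A=|h_1\otimes\dots\otimes h_k\rangle\langle g_1\otimes\dots\otimes g_k|$. Up to $O_\la(N^{-1})$, the average of the $i$th main term is
\[
\Tr\big(A(-\Delta_{x_i})\gamma_N^{(k)}\big)+2\kappa\Tr\big((A\otimes1)\eta(x_i-x_{k+1})\gamma_N^{(k+1)}\big).
\]
The first operator has finite rank. The second satisfies the hypothesis of Lemma \ref{lem:loc}, since $\eta$ has compact support and the $g_l$, $h_l$ decay. The $i$th term therefore converges to
\[
\int\prod_l\ip{\phi}{h_l}\prod_{l\ne i}\ip{g_l}{\phi}\;\ip{g_i}{-\Delta\phi+2\kappa(\eta*|\phi|^2)\phi}\,d\mu.
\]
Summing over $i$, and treating $M(h,g)$ in the same way, we obtain $\cX_\la F(\Gamma_\mu)$.
\end{proof}

\section{Convergence of the Hamiltonian flows}\label{sec:flows}

In this section we prove Theorem \ref{thm:flow}. Let $E=\sup_N\cH_N(\rho_N)$, and recall that $\cH_N$ is conserved.

\subsection{The GP Hamiltonian flow}
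\begin{proof}[Proof of Theorem \ref{thm:flow}\ref{f1}]
For $F\in\cP$,
\begin{equation}\label{Nflow}
\Tr(F_{N,\la}\rho_N(t))-\Tr(F_{N,\la}\rho_N(t'))=\int_{t'}^t\{F_{N,\la},\cH_N\}(\rho_N(s))\,ds.
\end{equation}
This is immediate for vectors in the domain of $H_N$, and extends to $\cQ_N$ by density and \eqref{bform}. By Theorem \ref{thm:main}\ref{m1} and Proposition \ref{prop:vf}, for each $\la$ and all large $N$,
\[
\big|\Tr(F_N^0\rho_N(t))-\Tr(F_N^0\rho_N(t'))\big|\le C\la^{-1/2}+C_\la(1+E)|t-t'|.
\]
The Arzel\`a--Ascoli argument, applied to a countable separating subset of $\cP$, gives a subsequence converging locally uniformly to a continuous curve $\Gamma(t)=\Gamma_{\mu_t}$. The energy bound is Theorem \ref{thm:main}\ref{m2}.

Let $N\to\infty$ in \eqref{Nflow} with $\la$ fixed. The integrand is bounded by $C_\la(1+E)$, so Proposition \ref{prop:vf} and Fatou's lemma yield
\[
\Big|F(\Gamma(t))-F(\Gamma(0))-\int_0^t\cX_\la F(\Gamma(s))\,ds\Big|\lesssim(1+E)(1+|t|)\la^{-\theta/2}.
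\]
Letting $\la\to\infty$ and using \eqref{Xla} proves \eqref{GPeq}.
\end{proof}

Following \cite{ALR}, we pass from \eqref{GPeq} to trajectories. We use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}, which reads as follows. Let $(\nu_t)_{t\in I}$ be a weakly continuous curve of probability measures on $\R^\N$, with $I$ a compact interval. Suppose that it solves the continuity equation, against smooth cylindrical functions, for a Borel vector field whose components are $d\nu_t\,dt$-integrable. Then there is a probability measure on $C(I;\R^\N)$ with time marginals $\nu_t$ which is carried by integral curves of the field, understood coordinate by coordinate.

\begin{lemma}\label{lem:super}
Let $\Gamma_{\mu_t}$ be a limit as in Theorem \ref{thm:flow}\ref{f1}, and let $I$ be a compact interval. There is a random weakly continuous path $\psi(t)$, $t\in I$, in the unit ball of $L^2$ such that $\psi(t)$ has law $\mu_t$. Almost surely, $\int_I\cH_{NLS}(\psi(t))\,dt<\infty$ and $\psi$ solves \eqref{nls} in the sense of distributions.
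\end{lemma}
\begin{proof}
Embed the unit ball in $\R^\N$ through the real and imaginary parts of the Hermite coefficients. The image is compact. Each component of $\cX$ is bounded by a multiple of $1+\cH_{NLS}$, and is therefore integrable. Equation \eqref{GPeq} is the continuity equation tested against phase-invariant monomials. For the other monomials both sides vanish, by the phase invariance of $\mu_t$. Polynomials are dense in $C^1$ on compact sets, so the superposition principle applies.
\end{proof}

\subsection{Data of bounded energy in dimensions $d\le4$}
We use two facts about \eqref{nls} for $d\le4$.
\begin{itemize}
\item It is globally well posed in $H^1$, with conservation of mass and energy. See \cite{Caz} for $d\le3$ and \cite{RV} for $d=4$.
\item Every distributional solution in $L^\infty(I;H^1)$, with $I$ an open interval, is an orbit of $S_t$. See \cite{Kato,Caz} for $d\le3$ and \cite[Theorem 1.1]{CHS} for $d=4$.
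\end{itemize}
It follows that $S_t$ is weakly continuous on bounded subsets of $H^1$. Indeed, by local compactness in $L^3$, a weak limit of solutions bounded in $L^\infty H^1$ is again a solution.

To apply the uniqueness statement we need a pointwise bound on $\mu_t$, which we obtain from a spectral cutoff.

\begin{lemma}\label{lem:cut}
Suppose that $\rho_N\to\Gamma_\mu$ and that $\rho_N$ is supported in the spectral subspace $\{H_N\le MN\}$. Then $\|\nabla\phi\|_2^2\le M+1$ for $\mu$-a.e.\ $\phi$.
\end{lemma}
\begin{proof}
Let $F(\phi)=\|\Pi\nabla\phi\|_2^2$ and $A=H_N/N$. The operator $L=F_{N,\la}$ is nonnegative and preserves $\cQ_N$. As forms on $\cQ_N$ we have $F_N^0\le A$, and hence $L\le A+C\la^{-1/2}$. By Proposition \ref{prop:vf} and polarization, the form $[L,A]$ is bounded by $C_\la N^{-1}\|\cdot\|_*\|\cdot\|_*$. Thus $\|[L,(1+A)^{-1}]\|\to0$ as $N\to\infty$. By Stone--Weierstrass, $\|[L,\chi(A)]\|\to0$ for every $\chi\in C_c([0,\infty))$.

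Choose $0\le\chi\le1$, equal to $1$ on $[0,M]$ and supported in $[0,M+1]$. Since $\chi(A)\rho_N=\rho_N$,
\[
\Tr(L^k\rho_N)=\Tr\big((\chi(A)L\chi(A))^k\rho_N\big)+o(1)\le(M+1+C\la^{-1/2})^k+o(1).
\]
On the other hand, $\|L^k-(F_N^0)^k\|\lesssim_k\la^{-1/2}$ and $\Tr((F_N^0)^k\rho_N)\to\int F^kd\mu$. Letting $N\to\infty$ and then $\la\to\infty$ gives $\int F^kd\mu\le(M+1)^k$ for all $k$. Hence $F\le M+1$ almost everywhere. Finally, let $\Pi$ increase to the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}\ref{f2}]
It suffices to show that every limit $\Gamma_{\mu_t}$ from part \ref{f1} satisfies $\mu_t=(S_t)_*\mu_0$. For integers $M>2E$, let $P=1(H_N\le MN)$ and $\rho_N^M=P\rho_NP/\Tr(P\rho_N)$. Markov's inequality gives $\Tr((1-P)\rho_N)\le E/M$, so that
\[
\cH_N(\rho_N^M)\le2E,\qquad\sup_t\|\rho_N^M(t)-\rho_N(t)\|_1\lesssim(E/M)^{1/2}.
\]
After a diagonal extraction, $\rho_N^M(t)\to\Gamma_{\mu_t^M}$ for all $M$ and $t$. By Lemma \ref{lem:cut}, the paths given by Lemma \ref{lem:super} for $\mu_t^M$ lie in $L^\infty H^1$. They are therefore orbits of $S_t$, and $\mu_t^M=(S_t)_*\mu_0^M$.

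As $M\to\infty$, the trace-norm bound shows that $\mu_t^M\to\mu_t$ weakly for every $t$. Moreover $\int\|\nabla\phi\|_2^2\,d\mu_0^M\le2E$. Hence the measures $\mu_0^M$ and $\mu_0$ give uniformly small mass to the complement of a large $H^1$ ball, on which $S_t$ is weakly continuous. It follows that $(S_t)_*\mu_0^M\to(S_t)_*\mu_0$, which proves the claim.

If $\mu_0$ is carried by the unit sphere, the limits have trace one. Weak-$*$ convergence of states to a state implies convergence in trace norm. Applying this along sequences $t_N\to t$ gives local uniformity.
\end{proof}

\subsection{Well-prepared data in any dimension}
We close with a relative energy argument of the kind used in \cite{Struwe}.

\begin{proof}[Proof of Theorem \ref{thm:flow}\ref{f3}]
Take any limit from part \ref{f1}, and let $\psi(t)$ be the random path of Lemma \ref{lem:super} on $[0,T]$. The measure $\mu_0$ is carried by the circle $\{e^{i\vartheta}\phi(0)\}$. After multiplying each path by a constant phase, we have $\psi(0)=\phi(0)$. By part \ref{f1} and conservation of energy for $\phi$,
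\begin{equation}\label{enin}
\mathbb E\,\cH_{NLS}(\psi(t))\le\cH_{NLS}(\phi(t)).
\end{equation}
In this proof constants may depend on $\phi$. Put $z=\psi-\phi$ and $\Lambda=i\partial_t\phi$, and define
\[
\alpha=-2\Re\ip{\phi}{z},\qquad\beta=2\Re\ip{\Lambda}{z},\qquad R=\cH_{NLS}(\psi)-\cH_{NLS}(\phi)-\beta+\alpha.
\]
Since $\|\psi\|_2\le1=\|\phi\|_2$, we have $\alpha\ge\|z\|_2^2$. The pointwise inequality $|\phi+z|^4-|\phi|^4-4\Re(|\phi|^2\bar\phi z)\ge\frac13|z|^4$ then gives
\[
R\ge\|z\|_2^2+\tfrac\kappa3\|z\|_4^4.
\]

The difference solves $i\partial_tz=\cL z+\mathcal N$, where
\[
\cL z=-\Delta z+2\kappa(2|\phi|^2z+\phi^2\bar z),\qquad|\mathcal N|\lesssim\kappa(|z|^2+|z|^3).
\]
In particular $\|\mathcal N\|_1\lesssim R$. The real-linear operator $\cL$ is symmetric for $\Re\ip{\cdot}{\cdot}$, and it satisfies $\cL(i\phi)=i\Lambda$ and $\partial_t\Lambda=-\cL(i\Lambda)$. The regularity of $\phi$ allows us to use $\phi$ and $\Lambda$ as test functions, and we find
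\begin{align*}
\tfrac{d}{dt}\Re\ip{\phi}{z}&=\Re\ip{-i\Lambda+\cL(i\phi)}{z}+\Re\ip{i\phi}{\mathcal N}=O(R),\\
\tfrac{d}{dt}\Re\ip{\Lambda}{z}&=\Re\ip{\partial_t\Lambda+\cL(i\Lambda)}{z}+\Re\ip{i\Lambda}{\mathcal N}=O(R).
\end{align*}
Together with \eqref{enin}, this gives
\[
\mathbb ER(t)\le\mathbb E(\alpha-\beta)(t)\lesssim\int_0^t\mathbb ER(s)\,ds.
\]
By Gr\"onwall's inequality $\mathbb ER=0$, so $\mu_t$ is carried by the circle through $\phi(t)$. All limit points thus coincide, and trace-norm convergence follows as in part \ref{f2}.
\end{proof}

\end{document}
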